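\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\kk}{\mathbf k}
\newcommand{\state}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}

\title{\bf SLOW MODES IN A SINGLE REALIZATION\\ OF THE KRAICHNAN FLOW}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The slow mode expansion of the velocity-averaged Lagrangian
transition probabilities in the Kraichnan model is shown to have an almost sure
counterpart, valid to all orders, for every roughness exponent and every
dimension $d\ge2$. The modes are random, their exponents are deterministic, and
for $d\ge3$ there are infinitely many of them.
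\end{abstract}

\section{AVERAGED VERSUS QUENCHED}

A scalar carried by an incompressible flow obeys the equation
\begin{equation}
\partial_tT=-\,v\cdot\nabla T+\kappa\Delta T .
\end{equation}
Its value at a point is an average of earlier values over the endpoints of
backward particle trajectories. The small scale structure of $T$ is therefore
decided by the way in which the law of the endpoint depends on the starting
point.

In the model of Kraichnan \cite{Kr} the velocity is Gaussian and white in time,
and the variance of its increments over a distance $r$ is proportional to
$r^\xi$, with $0<\xi<2$. The anomalous scaling of the scalar at $\kappa=0$ was
traced in \cite{GK,CFKL,SS} to zero modes of the operators ${\cal M}_n$ which
generate the relative motion of $n$ particles. The Lagrangian explanation,
proposed in \cite{BGK} and presented in the lecture \cite{Ga}, is an expansion
of the velocity-averaged transition probabilities of nearby particles,
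\begin{equation}\label{averaged}
P_n(t;\underline x/L,\underline y)\ \sim\ \sum_i L^{-\sigma_i}\,
f_i(\underline x)\,\overline{g_i(t,\underline y)},\qquad L\to\infty .
\end{equation}
Here $\underline x/L$ are the initial positions, and the slow modes $f_i$ are
the zero modes and their descendants. It is also stressed in \cite{Ga} that the
trajectories remain random after the velocity has been fixed. There are thus
quenched transition probabilities, of which $P_n$ is only the mean. Two
questions arise:
\begin{enumerate}
\item Is there an expansion like (\ref{averaged}) before the average is taken?
\item If so, does it contain infinitely many modes, or does a fixed flow forget
all but finitely many features of the initial position faster than any power?
\end{enumerate}
Expansion (\ref{averaged}) answers neither. The modes of a fixed flow must be
random, and a random operator of finite rank may well have a mean of infinite
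rank. We answer the first question for all $d\ge2$ and the second for all
$d\ge3$, in both cases for every $\xi\in(0,2)$.

The quenched probabilities were constructed by Le Jan and Raimond \cite{LR}.
Rigorous work on them has dealt mostly with averages: bounds on the Green
functions of ${\cal M}_n$ \cite{Ha}, and anomalous dissipation and
regularization in mean square \cite{Ro,GGM,DGP}. The closest results on the
small scale structure in a fixed flow concern time-independent velocities with a
small Hurst exponent. For those, Armstrong, Bou-Rabee and Kuusi \cite{ABK}
proved anomalous regularization. Armstrong and Zahedi \cite{AZ} computed the
anomalous exponents to leading order, by comparing the coarse-grained gradient
with a product of random matrices, one for each scale. We also use a product over
scales. In our setting it is an exact product of operators, and no parameter is
small.

The second question asks for lower bounds on all Lyapunov exponents of this
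product. For scalars on the torus, with smooth velocities and $\kappa>0$, the
top exponent has been bounded from below in \cite{HPRY,CC,St}. From
\cite{CC,St} we take the idea of applying It\^o's formula to the logarithm of a
weak norm, and of winning because the noise acts in enough directions. We shall
need it at $\kappa=0$, for a rough velocity, and for any number of solutions at
once.

\section{THE FLOW SEEN FROM A TRAJECTORY}

Put $\gamma=2-\xi$ and $\nu=d/\gamma>1$. We write $\hat x=x/|x|$, denote by
$P_q$ the projection orthogonal to $q$, and set
$C_s=\int(1-\cos p_1)|p|^{-d-s}dp$ for $0<s<2$. Up to a choice of the unit of
time, the scale invariant Kraichnan model is given by the divergence-free matrix
\begin{equation}\label{a}
a(x)=q_0\int(1-\cos q\cdot x)\,\frac{P_q\,dq}{|q|^{d+\xi}}
=\frac{|x|^\xi\big[(d-1+\xi)I-\xi\,\hat x\otimes\hat x\big]}{(d-1)\gamma^2},
\qquad q_0=\frac{d+\xi}{(d-1)\gamma^2C_\xi}.
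\end{equation}
As in (\ref{averaged}), only relative positions matter. We measure them from a
reference particle, that is, we use the quasi-Lagrangian frame of \cite{BL}. The
time integral of the velocity in this frame is the centered Gaussian field $W$
with
\begin{equation}\label{cov}
\E\,W_t(x)\otimes W_s(y)=\min(t,s)\,\big[a(x)+a(y)-a(x-y)\big].
\end{equation}
``Almost surely'' will always refer to $W$. We may write
$W_t=\sum_m\sigma_mW^m_t$, with divergence-free fields $\sigma_m$ and
independent Brownian motions $W^m$.

One particle diffuses with the self-adjoint generator $\A=\nabla\cdot a\nabla$.
The variable $\varrho=|x|^\gamma$ has the generator
$\varrho\,\partial_\varrho^2+\nu\,\partial_\varrho$, so $2\varrho$ is a squared
Bessel process of dimension $2\nu>2$. Hence the particle reaches neither the
origin nor infinity, and
\begin{equation}\label{exp}
e^{t\A}e^{\lambda\varrho}=(1-\lambda t)^{-\nu}
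\exp\frac{\lambda\varrho}{1-\lambda t}\qquad(\lambda t<1).
\end{equation}
Started from $\varrho=0$, the radial process at time $t$ has the law of
$|x|^\gamma$ under the density
$p_t(x)={\rm const}\;t^{-\nu}e^{-|x|^\gamma/t}$.

By Theorem 3.2 of \cite{LR}, the series
\begin{equation}\label{chaos}
K_{s,t}=\sum_{n\ge0}\ \sum_{m_1,\dots,m_n}\
\int\limits_{s<s_1<\dots<s_n<t}\!\! e^{(s_1-s)\A}(\sigma_{m_1}\!\cdot\!\nabla)\,
e^{(s_2-s_1)\A}\cdots(\sigma_{m_n}\!\cdot\!\nabla)\,e^{(t-s_n)\A}\,
dW^{m_1}_{s_1}\cdots dW^{m_n}_{s_n}
\end{equation}
defines random Markov operators on $L^2(\R^d)$. They satisfy
$K_{s,u}=K_{s,t}K_{t,u}$ and $\E K_{s,t}=e^{(t-s)\A}$, and $K_{s,t}$ depends
only on the increments of $W$ in $[s,t]$. The density $\theta_t=K^*_{0,t}\theta$
obeys
\begin{equation}\label{weak}
d\!\int\theta_tf=\int\theta_t\,\nabla f\cdot dW_t+\Big(\int\theta_t\,\A f\Big)dt,
\qquad f\in C_c^\infty .
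\end{equation}
The operators $\sigma_m\cdot\nabla$ are antisymmetric. So $K^*_{s,t}$ is given
by the series (\ref{chaos}) for the reversed noise, and it is Markov too. In
particular both operators contract $L^2$, and Jensen's inequality gives
\begin{equation}\label{jensen}
\E\,(K^*_{s,t}\theta)^2\le e^{(t-s)\A}\theta^2 .
\end{equation}
The kernel $K_{0,t}(x,\cdot)$ is the quenched transition probability. The mean
of a product of $n$ such kernels evolves with the generator
$\sum_i\A_i+\sum_{i<j}[a(x_i)+a(x_j)-a(x_i-x_j)]:\nabla_i\nabla_j$. This is the
$\kappa=0$ operator $-{\cal M}_{n+1}$ of \cite{Ga}, written in the differences
from one of the particles.

To state the result, put
\[
c_0=\frac{\gamma}{4(d+\gamma)},\qquad b=\frac1{c_0},\qquad
\T=\{b^k:k\in\mathbb Z\},\qquad \ell_t=t^{1/\gamma}.
\]
Let $\Hs_t$ be the Hilbert space of densities with the norm
\[
\|\theta\|_{\Hs_t}^2=t^\nu\int\theta^2\,e^{c_0|x|^\gamma/t}\,dx ,
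\]
and let $\Hs_t^*$ be its dual for the pairing $\int u\theta$. The dual contains
all bounded functions. By $\|\varphi\|_r$ we denote the root mean square of
$\varphi$ over the ball $B_r$ centered at the origin. Constants $c,C>0$ depend
on $d$ and $\xi$ only, unless indicated otherwise, while terms $o(1)$ may be
random.

\state{Theorem} {\it Let $d\ge2$ and $0<\xi<2$. There is a deterministic
sequence $0=h_0<h_1\le h_2\le\dots$, finite or infinite, and there are random
functions $\varphi_j\in L^2_{\rm loc}(\R^d)$, $\psi_j(t)\in\Hs_t$,
$u_j(t)\in\Hs_t^*$ $(t\in\T)$, with $\varphi_0=1$, such that almost surely the
following holds.
\begin{enumerate}
\item For $t\in\T$ and almost every $x$, the kernel $K_{0,t}(x,\cdot)$ has a
density in $\Hs_t$. For every $h>0$, as $r\to0$,
\begin{equation}\label{main}
\bigg(\frac1{|B_r|}\int_{B_r}\Big\|K_{0,t}(x,\cdot)
-\sum_{h_j<h}\varphi_j(x)\,\psi_j(t)\Big\|^2_{\Hs_t}dx\bigg)^{1/2}
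\le\ r^{\,h-o(1)} .
\end{equation}
\item The $\varphi_j$ are linearly independent. Every non-zero combination
$\varphi$ of those with a common exponent $h$ satisfies
$\|\varphi\|_r=r^{h+o(1)}$, both as $r\to0$ and as $r\to\infty$.
\item The modes are conserved by the fixed flow: for $s<t$ in $\T$,
\[
\varphi_j=K_{0,t}u_j(t),\quad u_j(s)=K_{s,t}u_j(t),\quad
\psi_j(t)=K^*_{s,t}\psi_j(s),\quad \int u_i(t)\psi_j(t)=\delta_{ij},
\]
and $\|u_j(t)\|_{\Hs_t^*}=\ell_t^{\,h_j+o(1)}$ as $t\to\infty$. Conversely, if
$u(s)=K_{s,t}u(t)$ for all $s<t$ in $\T$ and
$\|u(t)\|_{\Hs_t^*}=O(\ell_t^{\,h})$ as $t\to\infty$, then $K_{0,t}u(t)$ is a
combination of the $\varphi_j$ with $h_j\le h$.
\item $h_1\ge1-\xi/2$ and $h_j\ge c\,j^{(2-\xi)/(2d)}$.
\item If $d\ge3$, the sequence is infinite, $h_1<1$, and $h_j\le C^j$.
\end{enumerate}}

The restriction to $\T$ is only a convenience. By Lemma 2 below, (\ref{main})
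holds almost surely at any other fixed time $t$, with the same $\varphi_j$: one
composes it with $K_{s,t}$, where $s\in\T$ and $s\le c_0t$. For the heat kernel,
which is the formal limit $\xi=0$, (\ref{main}) is Taylor's formula. There $h_j$
grows like $j^{1/d}$, which is the order given by item 4.

Multiplying copies of (\ref{main}) gives the quenched form of (\ref{averaged})
for any number of particles. Its modes are the products
$\varphi_{j_1}(x_1)\cdots\varphi_{j_n}(x_n)$, with exponents
$h_{j_1}+\dots+h_{j_n}$. One family of functions thus serves for all $n$.

There is also a consequence for the scalar. Count time backwards from the moment
of observation, which does not change the law of the velocity. An unforced
scalar that was equal to $T_0\in\Hs_t^*$ a time $t$ earlier is $T=K_{0,t}T_0$.
Simultaneously for all $T_0$,
\begin{equation}
\Big\|T-\sum_{h_j<h}c_j\varphi_j\Big\|_r\le r^{\,h-o(1)}\|T_0\|_{\Hs_t^*},
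\qquad c_j=\int\psi_j(t)\,T_0 .
\end{equation}
All such scalars therefore have Taylor expansions of every order around the
reference particle, in one random basis. For $d\ge3$, if $T_0$ lies outside a
proper closed subspace, the pointwise exponent of $T$ (in the $L^2$ sense) is
exactly $h_1\in[1-\xi/2,1)$.

\section{MEAN SQUARE ESTIMATES}

Let $\theta,\theta'\in L^2$ have compact support. Since
$|\theta_t|\le K^*_{0,t}|\theta|$ and mass is conserved, Jensen's inequality and
(\ref{exp}) bound all moments of $\int|\theta_t|(1+|x|)^m$, locally uniformly in
$t$. It\^o's product rule applied to (\ref{weak}) then extends from test
functions $f(x)f'(y)$ to all $C^2$ functions of $(x,y)$ with polynomially
bounded derivatives. For a function $\Psi(x-y)$ the terms with $a(x)$ and $a(y)$
cancel, by (\ref{cov}), and we are left with
\begin{equation}\label{ito}
\begin{split}
d\!\iint\theta_t(x)\theta'_t(y)\Psi(x-y)={}&
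\Big(\iint\theta_t(x)\theta'_t(y)\,(\A\Psi)(x-y)\Big)dt\\
&+\iint\theta_t(x)\theta'_t(y)\,\nabla\Psi(x-y)\cdot\big(dW_t(x)-dW_t(y)\big).
\end{split}
\end{equation}
The first consequence is the known formula for the anomalous dissipation,
compare \cite{BGK,DGP}.

\state{Lemma 1} {\it For $\theta\in L^2$,
$\ \E\|K^*_{s,s+t}\theta\|_{L^2}^2=\iint\theta(x)\,p_t(x-y)\,\theta(y)$.}

\medskip
It suffices to take $s=0$ and $\theta$ of compact support. The function
$\Gamma_t(z)=\E\int\theta_t(x+z)\theta_t(x)\,dx$ is bounded and continuous in
$z$. It tends uniformly to $\Gamma_0$ as $t\to0$, because $\theta_t\to\theta$ in
mean square. By (\ref{ito}) it solves $\partial_t\Gamma=\A\Gamma$ weakly, so it
is smooth for $z\ne0$, $t>0$. The diffusion avoids $0$ and $\infty$, and
It\^o's formula gives $\Gamma_t=e^{t\A}\Gamma_0$ off the origin. Averaging over
the sphere $|z|=r$ and letting $r\to0$, we get
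$\Gamma_t(0)=\int p_t\Gamma_0$. \hfill$\square$

\medskip
We use the Fourier transform $\tilde\theta(p)=\int e^{-ip\cdot x}\theta(x)\,dx$.
The function $\tilde p_t$ is a multiple of an isotropic $\gamma$-stable density.
Hence \cite{BG}
\begin{equation}\label{stable}
0<\tilde p_t(k)\le\min\{1,\ C(t|k|^\gamma)^{-1-\nu}\}.
\end{equation}
Dissipation suppresses large wavenumbers, and the growth of the length $\ell_t$
suppresses large distances. Together they make the evolution compact.

\state{Lemma 2} {\it Let $0\le s'<t$ and $0<s\le c_0t$. Then
$K^*_{s',t}:\Hs_s\to\Hs_t$ is almost surely a Hilbert--Schmidt operator, and its
Hilbert--Schmidt norm has a finite second moment.}

\medskip
Put $w=e^{c_0\varrho/s}$ and $\alpha=1-2c_0$, so that $1<2\alpha<2$ and
$\alpha(d+\gamma)>d$. We recall that $f(x)g(-i\nabla)$ belongs to the Schatten
class of order $p\in[1,2]$ if the $L^2$ norms of $f$ and of $g$ over unit cubes
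are $p$-summable (\cite{Si}, Theorem 4.5). Take $p=2\alpha$, $f=w^{-1/2}$ and
$g=\tilde p_{t-s'}^{\,1/2}$, which is allowed by (\ref{stable}). It follows that
the eigenvalues $\lambda_i$ of the positive operator
$w^{-1/2}\tilde p_{t-s'}(-i\nabla)w^{-1/2}$ satisfy
$\sum\lambda_i^\alpha<\infty$.

If $e_i$ is an orthonormal eigenbasis, the functions $\theta_i=w^{-1/2}e_i$ form
an orthonormal basis of $L^2(w\,dx)$. By H\"older's inequality, Lemma 1,
(\ref{jensen}) and (\ref{exp}),
\[
\E\int(K^*_{s',t}\theta_i)^2e^{c_0\varrho/t}
\le\lambda_i^\alpha\Big(\E\int(K^*_{s',t}\theta_i)^2e^{\varrho/2t}\Big)^{1-\alpha}
\le\lambda_i^\alpha\Big(2^\nu\!\int\theta_i^2e^{\varrho/t}\Big)^{1-\alpha}
\le2^\nu\lambda_i^\alpha .
\]
Summing over $i$ proves the lemma. \hfill$\square$

\medskip
To count the modes we follow volumes, as is done for attractors in \cite{CF}.
The count is analogous to that of harmonic functions of polynomial growth
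\cite{CM}.

\state{Lemma 3} {\it There are $n_0$ and $c>0$ with the following property. Let
$n\ge n_0$, let $\theta_1,\dots,\theta_n\in\Hs_1$ be deterministic, and let
$v(t)$ be the $n$-th root of the Gram determinant of the $K^*_{1,t}\theta_i$ in
$\Hs_t$. Then almost surely $v(t)^{1/2}\le\ell_t^{-c\,n^{1/(2\nu)}}$ for all
large $t\in\T$.}

\medskip
Let $\delta=b^{1/m}-1$ with a large integer $m$. Define $R$ and $\eta$ by
$e^{-c_0\delta R/4}=1/8$ and $\eta=e^{-c_0R}/8$. We use the norms
\[
\|\theta\|^2_{t,\eta}=t^\nu\int\theta^2\,(1+\eta\,e^{c_0\varrho/t}),
\]
which are equivalent to those of $\Hs_t$, uniformly in $t$. Put
$w=e^{c_0\varrho}$. From (\ref{exp}), treating $\varrho\le R$ and $\varrho>R$
separately,
\[
\eta\,e^{\delta\A}e^{c_0\varrho/(1+\delta)}
\le(1+C\delta)\,\eta\,w\,e^{-c_0\delta\varrho/4}
\le\tfrac18(1+C\delta)(1+\eta w).
\]
By (\ref{stable}), $\tilde p_\delta\le\frac18$ outside a ball
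$|k|^\gamma\le C/\delta$. Let $\Pi$ be the Fourier projection on this ball.
Lemma 1 and (\ref{jensen}) give
\[
\E\|K^*_{1,1+\delta}\theta\|^2_{1+\delta,\eta}
\le(1+C\delta)\big(\tfrac14\|\theta\|^2_{1,\eta}+\|\Pi\theta\|_{L^2}^2\big).
\]
For any family $e_i$ which is orthonormal in $\|\cdot\|_{1,\eta}$,
\[
\sum_i\|\Pi e_i\|^2_{L^2}\le\|\Pi(1+\eta w)^{-1/2}\|_{\rm HS}^2
\le C\delta^{-\nu}\int\frac{dx}{1+\eta w}\le C\delta^{-2\nu}.
\]
So if $\delta$ is small and $n\ge C_1\delta^{-2\nu}$, the arithmetic mean of
$\E\|K^*_{1,1+\delta}e_i\|^2_{1+\delta,\eta}$ over $i\le n$ is at most
$\frac12$.

The $n$-th root of a Gram determinant does not exceed the mean of its diagonal
entries. By scaling and independence, this root, computed in the norms
$\|\cdot\|_{t,\eta}$, is therefore at least halved in conditional mean at each
step $t\to(1+\delta)t$. After $mk$ steps we get $\E v(b^k)=O(2^{-mk})$. By the
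Borel--Cantelli lemma, $v(b^k)\le(3/4)^{mk}$ for large $k$. The condition on $n$
allows $m\ge c\,n^{1/(2\nu)}$. \hfill$\square$

\section{THE RENORMALIZATION COCYCLE}

We now prove items 1--4. All times in this section belong to $\T$.

The rescaling $W_t(x)\mapsto b^{-1/\gamma}W_{bt}(b^{1/\gamma}x)$ preserves the
law of $W$. It shifts the independent blocks of noise on the intervals
$(b^k,b^{k+1}]$, so it is invertible and ergodic. We call a sequence indexed by
$\T$ stationary if it is generated by this shift. The maps
$\theta\mapsto t^\nu\theta(\ell_t\,\cdot)$ identify $\Hs_t$ isometrically with
$\Hs_1$. They turn the operators $K^*_{t,bt}$ into a stationary sequence of
compact operators on $\Hs_1$, whose norms are square integrable by Lemma 2. Mass
is conserved and $|\int\theta|\le C\|\theta\|_{\Hs_t}$. Hence the top Lyapunov
exponent of their product is non-negative, and in particular finite.

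These are the hypotheses of the semi-invertible Oseledets theorem (\cite{GQ},
Theorem 2.10). In our notation it gives deterministic numbers
$\chi_0<\chi_1<\dots$, finite in number or tending to infinity, and for each $l$
a stationary splitting
\begin{equation}
\Hs_t=E_0(t)\oplus\dots\oplus E_l(t)\oplus F_l(t)
\end{equation}
with the following properties.
\begin{itemize}
\item The $E_i$ have finite deterministic dimensions. The operator $K^*_{s,t}$
maps $E_i(s)$ onto $E_i(t)$ and $F_l(s)$ into $F_l(t)$.
\item As $t\to\infty$, non-zero vectors of $E_i$ evolve with norm
$\ell_t^{-\chi_i+o(1)}$, and vectors of $F_l$ with norm at most
$\ell_t^{-\chi_{l+1}+o(1)}$. If the list ends at $\chi_l$, then $\chi_{l+1}$ may
be replaced by any number.
\item The norms of the projections are $\ell_t^{\,o(1)}$ as $t\to0$ and as
$t\to\infty$.
\end{itemize}
We need two standard complements. First, by the uniform boundedness principle
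the bound on $F_l$ holds for the operator norm. By Kingman's theorem this norm
has the same rate in both time directions, so
\begin{equation}\label{Fbound}
\big\|K^*_{s,t}|_{F_l(s)}\big\|\le(\ell_s/\ell_t)^{\chi_{l+1}-o(1)}
\end{equation}
when $t\to\infty$ at fixed $s$, and when $s\to0$ at fixed $t$. Second, on $E_i$
we have a finite-dimensional cocycle with a single exponent. Kingman's theorem
for its norm and Birkhoff's theorem for its determinant show that all singular
values of $K^*_{s,t}|_{E_i(s)}$ are $(\ell_s/\ell_t)^{\chi_i+o(1)}$ in both
limits.

\state{The modes} Choose a basis $\psi_j(1)$ in each $E_i(1)$ and transport it
by $K^*$ to all $t\in\T$. Let $u_j(t)\in\Hs_t^*$ be the corresponding coordinate
functionals. Then $u_j(s)=K_{s,t}u_j(t)$. If $u$ is a combination of the $u_j$
belonging to $E_i$, the properties just listed give
\begin{equation}\label{ugrowth}
\|u(t)\|_{\Hs_t^*}=\ell_t^{\,\chi_i+o(1)}\|u(1)\|_{\Hs_1^*}
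\qquad(t\to0\ \hbox{or}\ t\to\infty),
\end{equation}
uniformly in $u$.

For every $r$ and $s$, the space $L^2(B_r)$ embeds continuously in $\Hs_s$. By
Lemma 2, $K^*_{0,t}:L^2(B_r)\to\Hs_t$ is Hilbert--Schmidt, so it has a kernel
$K_{0,t}(x,\cdot)\in\Hs_t$. We may therefore define
$\varphi_j=K_{0,t}u_j(t)\in L^2_{\rm loc}$, and this does not depend on $t$. The
sequence
\[
R_s^2=\frac1{|B_{\ell_s}|}\int_{B_{\ell_s}}\|K_{0,s}(x,\cdot)\|^2_{\Hs_s}\,dx
\]
is stationary and integrable. Hence $R_s\le\ell_s^{\,o(1)}$ at both ends of
$\T$.

Given $h>0$, choose $l$ maximal with $\chi_l<h$, and let $\Pi_l(s)$ be the
projection on $F_l(s)$. For $s<t$,
\begin{equation}\label{rem}
K_{0,t}(x,\cdot)-\sum_{j:\ \psi_j\in E_0\oplus\dots\oplus E_l}
\varphi_j(x)\,\psi_j(t)=K^*_{s,t}\,\Pi_l(s)\,K_{0,s}(x,\cdot).
\end{equation}
By (\ref{Fbound}), the root mean square of the right hand side over
$B_{\ell_s}$ is at most $\ell_s^{\,h-o(1)}$ as $s\to0$. Other radii are covered
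by enlarging the ball by a bounded factor. This is (\ref{main}), except that
some of the $\varphi_j$ might vanish or be dependent.

\state{Exact scaling} Fix $i$ and let $U_i$ be the span of the $u_j$ belonging
to $E_i$. Consider the linear map which sends $u\in U_i$ to the restriction of
$\varphi=K_{0,t}u(t)$ to $B_{\ell_t}$. Its kernel decreases with $t$, while its
dimension is stationary. The kernel is therefore a space $Z_i$ independent of
$t$, of deterministic dimension, and it consists of the $u$ for which
$\varphi\equiv0$.

Choose the bases so that some of the $u_j$ span $Z_i$, and discard these
indices. They contribute nothing to (\ref{rem}). We define the sequence $(h_j)$
by repeating each $\chi_i$ exactly $\dim U_i-\dim Z_i$ times.

Let $u\in U_i\setminus Z_i$. The bound
$\|\varphi\|_{\ell_t}\le R_t\|u(t)\|_{\Hs_t^*}\le\ell_t^{\,\chi_i+o(1)}$ is
immediate. For the opposite bound, equip $U_i$ with the norm of $\Hs_t^*$ and
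the target with $\|\cdot\|_{\ell_t}$. The least non-zero singular value of our
map is then a positive stationary sequence. By Birkhoff's theorem it exceeds a
fixed positive number at times $t=b^k$, where $k$ runs through a set of positive
density in both directions. At those times, (\ref{ugrowth}) applied to $u-z$
with $z\in Z_i$ gives $\|\varphi\|_{\ell_t}\ge\ell_t^{\,\chi_i+o(1)}$. The ratio
of consecutive such $k$ tends to $1$, and $r^{d/2}\|\varphi\|_r$ is monotone in
$r$. So the bound holds for all radii. Independence of modes with different
exponents follows by letting $r\to0$. This proves items 1 and 2.

The direct part of item 3 holds by construction. For the converse, take $l$ with
$\chi_{l+1}>h$ as small as possible, and let $\theta\in F_l(1)$. Then
$\int u(1)\theta=\int u(t)K^*_{1,t}\theta\to0$. Thus $u(1)$ annihilates $F_l(1)$
and is a combination of the $u_j(1)$ belonging to $E_0,\dots,E_l$. These have
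exponents at most $h$. (If $h<\chi_0$, the same argument gives $u=0$.)

\state{The first two exponents} Put
$|\theta|_t=t^{\nu/2}\|\theta\|_{L^2}\le\|\theta\|_{\Hs_t}$. This weaker norm
detects the same exponents; see \cite{BP} for a general result of this kind.
Indeed, the minimum of $|\theta|_t/\|\theta\|_{\Hs_t}$ over $E_i(t)$ is positive
and stationary. So if the first non-zero component of $\theta\in\Hs_1$ lies in
$E_i(1)$, then $|K^*_{1,t}\theta|_t\ge\ell_t^{-\chi_i-o(1)}$ along a sequence
$t\to\infty$.

Now take a deterministic $\theta$ of compact support. Lemma 1 gives
$\E|K^*_{1,t}\theta|_t^2=O(1)$. If $\int\theta=0$, we may subtract $p_{t-1}(0)$
from the kernel $p_{t-1}$, and then
$\E|K^*_{1,t}\theta|_t^2=O(1/t)=O(\ell_t^{-\gamma})$. Apply the Borel--Cantelli
lemma to countable dense families of such $\theta$. The first estimate shows that
$\chi_0\ge0$, and hence $\chi_0=0$. The second shows that no function of mean
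zero has a component in a space $E_i$ with $\chi_i<\gamma/2$. These functions
have codimension one. Therefore $\dim E_0=1$ and $\chi_1\ge\gamma/2$, and we may
normalize $u_0=\varphi_0=1$.

\state{Counting} Suppose that $E_0\oplus\dots\oplus E_l$ has dimension at least
$n\ge n_0$. In a fixed countable dense subset of $\Hs_1$ we can find $n$ vectors
whose projections on this space at time $1$ are independent. Uniformly over unit
vectors $\theta$ in their span,
$\|K^*_{1,t}\theta\|_{\Hs_t}\ge\ell_t^{-\chi_l-o(1)}$. The same lower bound then
holds for $v(t)^{1/2}$, and Lemma 3 yields $\chi_l\ge c\,n^{\gamma/(2d)}$.
Discarding indices can only increase the $j$-th exponent, and the finitely many
$j<n_0$ are covered by $\chi_1\ge\gamma/2$. This proves item 4.

\section{FLUCTUATIONS OF A WEAK NORM}

Item 5 requires lower bounds on solutions, and mean square estimates do not
provide them. We shall use a homogeneous negative Sobolev norm. Such norms were
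studied in mean square in \cite{GGM}; here we need their fluctuations.

Let $\max(1,\gamma)<\beta<2$, $\varepsilon=2-\beta$ and $G(p)=|p|^{-d-\beta}$.
For real functions of mean zero with finite moments, put
\begin{equation}\label{forms}
\langle\theta,\theta'\rangle_G=\int G\,\tilde\theta\,\overline{\tilde\theta'}
=-C_\beta\iint\theta(x)\theta'(y)|x-y|^\beta,\qquad
D(\theta,\theta')=\int|p|^\gamma G\,\tilde\theta\,\overline{\tilde\theta'},
\end{equation}
and $D(\theta)=D(\theta,\theta)$. Formula (\ref{ito}) holds for
$\Psi(z)=-C_\beta|z|^\beta$. To see this, replace $|z|^2$ by $|z|^2+\eta^2$ and
let $\eta\to0$. The bounds $|\nabla\Psi|\le C|z|^{\beta-1}$ and
$|\A\Psi|\le C|z|^{\beta-\gamma}$ are uniform in $\eta$, so dominated
convergence applies. Since
$\A|z|^\beta=\gamma^{-2}\beta(\beta+d-\gamma)|z|^{\beta-\gamma}$, we obtain
\begin{equation}\label{dG}
d\langle\theta_t,\theta'_t\rangle_G=c_\beta\,D(\theta_t,\theta_t')\,dt+dM_t,
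\qquad c_\beta=\frac{\beta(\beta+d-\gamma)\,C_\beta}{\gamma^2\,C_{\beta-\gamma}}.
\end{equation}
Here $dM=\int\mathbf F\cdot dW$, where the vector field
$\mathbf F=\theta\,(\nabla\Psi*\theta')+\theta'(\nabla\Psi*\theta)$ has integral
zero. By (\ref{a}) and (\ref{cov}), the quadratic variation of $M$ grows at the
rate
\[
\Q(\theta,\theta')=q_0\int|q|^{-d-\xi}\,|P_q\tilde{\mathbf F}(q)|^2\,dq .
\]
Throughout this section $p'=q-p$. Using $P_qp'=-P_qp$, we find
\[
P_q\tilde{\mathbf F}(q)=i\int P_qp\,\big(G(p)-G(p')\big)\,
\tilde\theta(p)\,\tilde\theta'(p')\,dp .
\]
Split this integral according to which of $|p|$, $|p'|$ is smaller. The result
is
\begin{equation}\label{QV}
\Q(\theta,\theta')=\|V(\theta,\theta')+V(\theta',\theta)\|_{L^2}^2,\qquad
V(\theta,\theta')(q)=\int_{|p|<|p'|}\kk(q,p)\,f(p)\,g(p')\,dp,
\end{equation}
where $f=G^{1/2}\tilde\theta$, $\ g=|p|^{\gamma/2}G^{1/2}\tilde\theta'$, and
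\[
\kk(q,p)=\frac{q_0^{1/2}\,P_qp}{|q|^{(d+\xi)/2}}\
\frac{G(p)-G(p')}{\big(G(p)\,G(p')\,|p'|^\gamma\big)^{1/2}} .
\]
Note that $\|f\|^2=\|\theta\|_G^2$ and $\|g\|^2=D(\theta')$.

\state{Lemma 4} {\it Let $d\ge3$. If $\beta$ is close enough to $2$, there is a
constant $C_*$ such that, for every $j$ and every $G$-orthonormal family
$e_1,\dots,e_j$,}
\begin{align}
\tfrac12\,\Q(e_j,e_j)&\le(c_\beta-1)\,D(e_j),\label{diag}\\
\sum_{i<j}\Q(e_i,e_j)&\le\tfrac12\,D(e_j)+C_*\sum_{i<j}D(e_i).\label{off}
\end{align}

The idea behind (\ref{diag}) is the following. For $\beta$ near $2$ the norm
mainly sees a dipole moment. A wave of wavevector $q$ kicks this moment in the
$d-1$ directions orthogonal to $q$, and the logarithm of the length of a
Brownian motion drifts upwards in more than two dimensions. For $d=3$ the
comparison is a tie. It is broken by the uncertainty principle, since a packet
cannot be both concentrated in space and made of waves of one direction. The
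rest of this section is the proof.

\state{Separated wavenumbers} Write $V=V_0+V_1$, where $V_0$ comes from the
region $\Omega=\{|p|<|p'|/4\}$. In $\Omega$ we have
$\frac34<|q|/|p'|<\frac54$ and
\begin{equation}\label{kasym}
\kk(q,p)=q_0^{1/2}\,P_q\hat p\ |p|^{-d/2}\,(|p|/|q|)^{\varepsilon/2}\,m(q,p),
\end{equation}
where $m=(|p'|/|q|)^{(d+\beta-\gamma)/2}\big(1-(|p|/|p'|)^{d+\beta}\big)$. The
factor $m$ lies between two positive constants and equals $1+O(|p|/|q|)$,
uniformly in $\varepsilon$. By scaling and by symmetry around $q$,
\begin{equation}\label{N}
\int_{p:\,(q,p)\in\Omega}\kk\otimes\kk\ dp=N\,P_q,\qquad
N=\frac{q_0|S^{d-1}|}{d\,\varepsilon}+O(1)\quad(\varepsilon\to0).
\end{equation}
On the other hand, $C_\beta=|S^{d-1}|/(2d\varepsilon)+O(1)$ and
$C_{\beta-\gamma}=C_\xi+O(\varepsilon)$. With the value of $q_0$ in (\ref{a}),
this gives
\begin{equation}\label{cN}
c_\beta=(d-1)N+O(1).
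\end{equation}

Let $f,g$ be arbitrary unit vectors of $L^2$. Then $X(q,p)=f(p)g(p')$ is a unit
vector of $L^2(dq\,dp)$. By (\ref{N}), the function
$X_0=N^{-1}1_\Omega\,\kk\cdot V_0(q)$ is the orthogonal projection of $X$ on the
functions of the form $1_\Omega\,\kk(q,p)\cdot z(q)$. Hence
\begin{equation}\label{V0}
\|V_0\|^2=N(1-\Delta),\qquad \Delta=\|X-X_0\|^2 .
\end{equation}
Introduce the measures $\mu=|X|^2dq\,dp$ and $\mu_0=|X_0|^2dq\,dp$. Under $\mu$
the variables $p$ and $p'$ are independent. Under $\mu_0$, conditionally on $q$,
the variable $p$ has the density $1_\Omega|e\cdot\kk|^2/N$, where $e=e(q)$ is a
complex unit vector orthogonal to $q$. For every set $J$,
\begin{equation}\label{compare}
\big|\mu(J)^{1/2}-\mu_0(J)^{1/2}\big|\le\Delta^{1/2}.
\end{equation}

\state{Comparable wavenumbers} For $|p'|/4\le|p|<|p'|$ we have $|q|\le2|p'|$ and
$|G(p)-G(p')|\le C\,G(p')|q|/|p'|$. Therefore
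$|\kk|\le C|q|^{1-(d+\xi)/2}|p'|^{-\gamma/2}$.

Let $g_l$ be the $L^2$ norm of $g$ on $2^l\le|p'|<2^{l+1}$, and $f_l$ that of
$f$ on $2^{l-2}\le|p|<2^{l+1}$. The $l$-th shell in $p'$ contributes to $V_1$ at
most $C|q|^{1-(d+\xi)/2}\,2^{-l\gamma/2}f_lg_l\,1_{|q|<2^{l+2}}$. The scalar
product of the contributions of the shells $l$ and $l'$ is then at most
$C2^{-|l-l'|\gamma/2}f_lg_lf_{l'}g_{l'}$. Summing,
\begin{equation}\label{V1}
\|V_1\|^2\le C\sum_lf_l^2g_l^2\le C\,\mu\big(|p|>|p'|/8\big)\le C(\Delta+1/N).
\end{equation}
The last step uses (\ref{compare}) and (\ref{kasym}). Together with (\ref{V0})
we get
\begin{equation}\label{Vtot}
\|V\|^2\le N-N\Delta+C\sqrt{N\Delta+1},
\end{equation}
with $C$ independent of $\varepsilon$. Since
$\frac12\Q(e_j,e_j)=2\|V(e_j,e_j)\|^2$, the relations (\ref{cN}) and
(\ref{Vtot}) already prove (\ref{diag}) for $d\ge4$. They prove it for $d=3$ as
well once we know that
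\begin{equation}\label{unc}
\inf_{f,g}\,N\Delta\ \longrightarrow\ \infty\qquad\hbox{as }\varepsilon\to0 .
\end{equation}

\state{The uncertainty principle} Suppose that (\ref{unc}) fails, so that
$N\Delta\le M$ for some $M>0$ along a sequence $\varepsilon\to0$. Then
$\mu-\mu_0\to0$ in total variation.

We first show that $g$ concentrates on a null set of directions. For unit
vectors $\omega$ let
\[
Y(\omega)=\int(\hat p\cdot\omega)^2|f(p)|^2dp-\frac1{d+2}.
\]
By independence,
\begin{equation}\label{Y}
\int Y(\hat p')^2\,d\mu=\int Y(\hat p')
\Big[(\hat p\cdot\hat p')^2-\frac1{d+2}\Big]d\mu .
\end{equation}
On the right we may replace $\mu$ by $\mu_0$, with an error $o(1)$. By
(\ref{kasym}), under $\mu_0$ and conditionally on $q$, the ratio $|p|/|q|$ tends
to zero in probability. Moreover, the law of $\hat p$ approaches the one with
density proportional to $|e\cdot\hat p|^2$. Both limits are uniform in $q$ and
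$e$. We may thus replace $\hat p'$ by $\hat q$. Since $e\perp q$, the limiting
conditional mean of $(\hat p\cdot\hat q)^2$ is $1/(d+2)$. So (\ref{Y}) tends to
zero.

Along a subsequence, the quadratic polynomials $Y$ converge. Their limit has the
spherical mean $\frac1d-\frac1{d+2}>0$, so its zeros form a closed null set $S$
of the sphere. If $S_\eta$ is the $\eta$-neighborhood of $S$, then
\begin{equation}\label{conc}
\mu(\hat p'\notin S_\eta)\to0\qquad\hbox{for every }\eta>0 .
\end{equation}

Next we show that $X_0$ cannot follow this concentration. For small $\rho>0$ let
$I=\{\rho<|p|/|p'|<1/4\}$. By symmetry, the conditional $\mu_0$-probability of
$I$ given $q$ is a number $\lambda/N$ independent of $q$ and $e$. By
(\ref{kasym}), $c\log(1/\rho)\le\lambda\le C\log(1/\rho)$ once $\varepsilon$ is
small. Fix $\rho$ so that $\lambda>4M$.

Call $q$ {\it heavy} if the integral of $|f|^2$ over
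$\frac45\rho|q|<|p|<\frac13|q|$ exceeds $\Lambda/N$, where $\Lambda$ is a large
constant. If $(q,p)\in\Omega$ and $q$ is heavy, the integral of $|f|^2$ over the
shell with radii $\frac12\rho|p'|$ and $\frac12|p'|$ exceeds $\Lambda/N$.
Markov's inequality in the variable $p'$, followed by (\ref{compare}), gives
\[
\mu_0(q\hbox{ heavy})\le\frac N\Lambda\,
\mu\Big(\frac\rho2<\frac{|p|}{|p'|}<\frac12\Big)+o(1)
\le\frac{C(\rho)+2M}\Lambda+o(1).
\]
Fix $\Lambda$ so that this is less than $1/8$, and put
\[
J=I\cap\{q\hbox{ not heavy}\}\cap\{\hat p'\notin S_\eta\}.
\]
On $I$ the conditional density of $p$ under $\mu_0$ is at most
$C(\rho)/(N|q|^d)$. The condition $\hat p'\notin S_\eta$ therefore removes
conditional probability at most $C(\rho)|S_\eta|/N$. Choosing $\eta$ small, we
obtain $\mu_0(J)\ge\lambda/(2N)$ for small $\varepsilon$.

On the other hand, if some pair $(q,p)\in J$ has a given value of $p'$, then $q$
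is not heavy. The integral of $|f|^2$ over the shell with radii $\rho|p'|$ and
$|p'|/4$ is then at most $\Lambda/N$. So by (\ref{conc}),
\[
\mu(J)\le\frac\Lambda N\,\mu(\hat p'\notin S_\eta)=o(1/N).
\]
Now (\ref{compare}) gives $\liminf N\Delta\ge2M$, a contradiction. This proves
(\ref{unc}) and hence (\ref{diag}).

\state{Off-diagonal terms} From now on $\beta$ is fixed, and constants may
depend on it. By (\ref{V0}) and (\ref{V1}), $\|V(e_j,e_i)\|^2\le CD(e_i)$. In
the first bound of (\ref{V1}) the two shells are comparable, so the factor
$|p|^{\gamma}$ can be moved from one function to the other. This gives
$\|V_1(e_i,e_j)\|^2\le CD(e_i)$.

It remains to treat $V_0(e_i,e_j)$. Take a small $\eta>0$, and split the
$p$-integral at the wavenumber $p_*$ defined by
$p_*^\gamma=\eta^{-1}\sum_{i<j}D(e_i)$. By (\ref{V0}), the squared norms of the
parts with $|p|>p_*$ sum to at most
\[
N\,p_*^{-\gamma}\sum_{i<j}D(e_i)\,D(e_j)=N\eta\,D(e_j).
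\]
For the parts with $|p|\le p_*$, we apply Bessel's inequality at fixed $q$ to
the orthonormal functions $G^{1/2}\tilde e_i$. With
$g=|p|^{\gamma/2}G^{1/2}\tilde e_j$ and (\ref{kasym}), the sum of their squared
norms is at most
\begin{align*}
\iint_{\Omega\cap\{|p|\le p_*\}}|\kk|^2\,|g(p')|^2
&\le C\int\min(1,p_*/|p'|)^\varepsilon\,|g(p')|^2dp'\\
&\le C\eta\,D(e_j)+C\,(p_*\eta^{-1/\varepsilon})^\gamma .
\end{align*}
In the last step the integral was split at $|p'|=p_*\eta^{-1/\varepsilon}$.
Choosing $\eta$ small and using (\ref{QV}), we arrive at (\ref{off}).
\hfill$\square$

\section{INFINITELY MANY MODES}

Let $d\ge3$ and fix $\beta$ as in Lemma 4. Take any $n$ linearly independent
deterministic functions $\theta_1,\dots,\theta_n\in L^2(B_1)$ of mean zero.
Orthonormalize their images under $K^*_{0,t}$ by the Gram--Schmidt procedure in
$\langle\cdot,\cdot\rangle_G$. Call the resulting vectors $e_j$ and the lengths
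$L_j$, and put $D_j=D(e_j)$. Then $(L_1\cdots L_j)^2$ is the determinant of the
Gram matrix of the first $j$ solutions. By (\ref{dG}), this matrix is a
continuous semimartingale.

Up to the first time $\tau$ at which the full determinant vanishes, It\^o's
formula gives $\log(L_1\cdots L_j)^2$ the drift
$c_\beta\sum_{i\le j}D_i-\frac12\sum_{i,i'\le j}\Q(e_i,e_{i'})$. Taking
differences,
\begin{equation}
d\log L_j^2=\Big[c_\beta D_j-\tfrac12\Q(e_j,e_j)-\sum_{i<j}\Q(e_i,e_j)\Big]dt
+dM_j,\qquad d\langle M_j\rangle=\Q(e_j,e_j)\,dt .
\end{equation}
By Lemma 4 the drift is at least $\frac12D_j-C_*\sum_{i<j}D_i$, and
$\Q(e_j,e_j)\le2c_\beta D_j$.

A given length may thus drift downwards, but only at a rate controlled by the
earlier vectors. This can be compensated by giving those vectors more weight.
Put
\begin{equation}
\Phi_t=\sum_{j=1}^nA^{-j}\log L_j^2,\qquad A=2+4C_* .
\end{equation}
The drift of $\Phi$ is at least $\frac14\sum_jA^{-j}D_j$. Since
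$\sum_jA^{-j}\le1$, its quadratic variation grows at a rate at most
$2c_\beta\sum_jA^{-j}D_j$. Hence $\exp(-\Phi_t/4c_\beta)$ is a positive local
supermartingale on $[0,\tau)$, and it is almost surely bounded there.

Each $L_j$ is at most the $G$-norm of the $j$-th solution, which is bounded on
finite time intervals. A finite $\tau$ would therefore force
$\Phi_t\to-\infty$. We conclude that
\begin{equation}\label{Phi}
\tau=\infty\qquad\hbox{and}\qquad\inf_{t\ge0}\Phi_t>-\infty
\qquad\hbox{almost surely.}
\end{equation}
In particular $K_{0,t}$ has infinite rank, despite the anomalous dissipation.

We now compare (\ref{Phi}) with the expansion. Set $h_j=\infty$ if the sequence
of exponents ends before the index $j$. Fix $h>0$ and write $h_j'=\min(h_j,h)$.
Integrate (\ref{rem}) against $\theta_i$, with $s=1$, and let $t\to\infty$ in
$\T$. The term $j=0$ is absent because $\int\theta_i=0$, and so
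\[
K^*_{0,t}\theta_i=\sum_{0<h_j<h}\Big(\int\varphi_j\theta_i\Big)\psi_j(t)
+O\big(\ell_t^{-h+o(1)}\big)\quad\hbox{in }\Hs_t,\qquad
\|\psi_j(t)\|_{\Hs_t}=\ell_t^{-h_j+o(1)} .
\]
In an exterior product, each $\psi_j$ can occur only once. The volume spanned in
$\Hs_t$ by the first $j$ solutions is therefore at most
$\ell_t^{-h_1'-\dots-h_j'+o(1)}$. By (\ref{forms}) and the Cauchy--Schwarz
inequality, $\|\theta\|_G\le C\ell_t^{\,\beta/2}\|\theta\|_{\Hs_t}$ for
functions of mean zero. Hence
\[
\log(L_1\cdots L_j)\le\Big[\sum_{i\le j}\big(\tfrac\beta2-h_i'\big)+o(1)\Big]
\log\ell_t .
\]
The weights $A^{-j}$ decrease, so $\Phi_t$ is a combination of these logarithms
with positive coefficients. This yields
\[
\Phi_t\le2\Big[\sum_{j\le n}A^{-j}\big(\tfrac\beta2-h_j'\big)+o(1)\Big]\log\ell_t .
\]
In view of (\ref{Phi}), the sum in the bracket cannot be negative. Letting
$h\to\infty$, we obtain for every $n$
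\begin{equation}\label{sum}
\sum_{j=1}^nA^{-j}h_j\ \le\ \frac\beta2\sum_{j=1}^nA^{-j}.
\end{equation}
Thus all $h_n$ are finite, and $h_n\le A^n$. The case $n=1$ gives
$h_1\le\beta/2<1$. This proves item 5 and completes the proof of the Theorem.
\hfill$\square$

\medskip
To sum up, slow modes are present in almost every realization of the Kraichnan
flow, at every roughness. They are the conserved quantities of polynomial growth
of that realization. They describe the dependence of the particle distribution
on its starting point to all orders, and in three or more dimensions their
sequence never ends.

Three things are not settled here. For $d=2$ the comparison (\ref{cN}) goes the
wrong way, and we have not shown that the sequence is infinite, or even that
$h_1$ is finite. The true growth of $h_j$ lies somewhere between a power of $j$
and an exponential. Finally, (\ref{main}) is an almost sure statement, and we
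have not shown that it can be averaged term by term. Moments are sensitive to
rare velocities, so we make no claim that the $h_j$ determine the dimensions of
the zero modes in (\ref{averaged}).

\end{document}
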